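\documentclass[reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
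\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}
\title[Finiteness of Fourier--Mukai partners]{Finiteness of Fourier--Mukai partners of hyper-K\"ahler manifolds\\[0.2em]\small (and of all holomorphic symplectic varieties)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kawamata conjectured that a smooth projective variety has only finitely many Fourier--Mukai partners. The conjecture is false in general. We prove it for projective hyper-K\"ahler manifolds of every deformation type, known or not, and more generally for every smooth complex projective variety with a holomorphic symplectic form.

The proof attaches to each partner a cusp of an arithmetic group, which is defined by the Looijenga--Lunts--Verbitsky algebra and topological K-theory. The cusp determines the integral Hodge structure on the second cohomology of the partner, together with its top intersection form. We then show that these data determine a holomorphic symplectic variety up to finitely many possibilities.
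\end{abstract}
\maketitle

\section{Introduction}

A \emph{Fourier--Mukai partner} of a smooth complex projective variety $X$ is a smooth projective variety $Y$ with an exact $\CC$-linear equivalence $D^b(Y)\simeq D^b(X)$. Kawamata \cite{Kaw02} conjectured that $X$ has only finitely many partners up to isomorphism. This is true when the canonical bundle is ample or anti-ample \cite{BO01}, for surfaces \cite{BM01,Kaw02}, and for abelian varieties \cite{Orl02,HNW11}. The set of partners is always at most countable \cite{AnT09}, but Lesieutre \cite{Les15} found blow-ups of $\PP^3$ for which it is infinite. The main open case is that of varieties with trivial canonical bundle.

Among these, the hyper-K\"ahler manifolds are the natural successors of K3 surfaces. Huybrechts and Nieper-Wisskirchen \cite{HNW11} proved that a partner of a hyper-K\"ahler manifold is hyper-K\"ahler. Taelman \cite{Tae23} proved that derived equivalences preserve the \emph{Looijenga--Lunts--Verbitsky (LLV) algebra} \cite{LL97,Ver96}, and deduced that partners have isomorphic \emph{rational} Hodge structures. Leijnse \cite{Lei26} and Abuaf \cite{Ab26} have studied the same questions for other holomorphic symplectic varieties. A finiteness theorem, however, requires \emph{integral} information. Beckmann obtained it for manifolds of $\mathrm{K3}^{[n]}$ type by exhibiting an explicit invariant lattice, and he showed that such a manifold has finitely many partners of $\mathrm{K3}^{[n]}$ type \cite[Theorem 9.4]{Bec23}. For a general deformation type no explicit lattice is available, and a partner is not known to lie in the same deformation class. In this paper we give an argument which needs neither fact.

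\begin{notation}\label{not:datum}
A \emph{symplectic variety} is a smooth connected complex projective variety $Y$, of dimension $d=2n>0$, with a nowhere degenerate holomorphic $2$-form. It need not be simply connected. We write
\[
H_Y=H^2(Y,\ZZ)/\text{torsion},\qquad P_Y(x)=\int_Y x^{d},
\]
and call $(H_Y,P_Y)$ the \emph{Fujiki datum} of $Y$. An isomorphism of Fujiki data is an isomorphism of integral Hodge structures which preserves the forms $P$. A \emph{hyper-K\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ for which $H^{2,0}(X)$ is spanned by a symplectic form. In that case $P_X=c_Xq_X^n$, where $q_X$ is the Beauville--Bogomolov form and $c_X>0$ is the Fujiki constant.
\end{notation}

\subsection{Kawamata's conjecture for symplectic varieties}
Our main result is the following.

\begin{theorem}\label{thm:main}
Every symplectic variety has only finitely many Fourier--Mukai partners up to isomorphism. In particular, this holds for every projective hyper-K\"ahler manifold.
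\end{theorem}

The theorem applies to the generalized Kummer and O'Grady types, and it makes no assumption on the second Betti number. It also applies to products of abelian varieties of even dimension with hyper-K\"ahler manifolds, and to their symplectic \'etale quotients. Two further classes follow at once.

\begin{corollary}\label{cor:main}
A smooth projective variety $X$ has only finitely many Fourier--Mukai partners in each of the following cases:
\begin{enumerate}
\item the canonical bundle of $X$ is torsion and the canonical cover is hyper-K\"ahler (for instance, $X$ is an Enriques manifold);
\item $X\times E$ is symplectic for an elliptic curve $E$.
\end{enumerate}
\end{corollary}

\subsection{The second cohomology of a partner}
Theorem \ref{thm:main} is the combination of two independent statements. The derived category enters only in the first.

\begin{theorem}\label{thm:data}
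The Fourier--Mukai partners of a symplectic variety $X$ have only finitely many Fujiki data up to isomorphism.
\end{theorem}

An equivalence does not respect the grading or the cup product. It does respect the Hodge operator, the LLV algebra $\fg$, and the lattice given by topological K-theory. Thus each partner $Y$ puts a new grading on $H^*(X,\QQ)$. We do not try to bound these gradings. We retain only the associated filtrations, which correspond to rational parabolic subgroups of a fixed reductive group. By reduction theory, they form finitely many orbits under the stabilizer of the lattice. The key observation (Proposition \ref{prop:filtration}) is that the filtration already determines $(H_Y,P_Y)$. The lattice recovers $H^0$, $H^2$ and $H^{2d}$ over $\ZZ$, and the algebra $\fg$ recovers multiplication by $H^2$.

\subsection{A Torelli theorem up to finite ambiguity}
The second statement concerns varieties with a given Fujiki datum. Neither the topological type nor a polarization is fixed.

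\begin{theorem}\label{thm:torelli}
Up to isomorphism, there are only finitely many symplectic varieties with a given Fujiki datum.
\end{theorem}

For hyper-K\"ahler manifolds with $b_2\ge5$, this is a consequence of known results: Huybrechts' finiteness theorems \cite{Huy03a,Huy18}, the global Torelli theorem, and the cone conjecture. In general, one has to bound in addition the covering group in the Beauville--Bogomolov decomposition, and to control the abelian factor, of which $H_Y$ sees only the invariant classes.

\begin{remark}\label{rem:inputs}
We use two recent preprints, each at one point. For $X$ not hyper-K\"ahler, we take from \cite{Ab26} the fact that a partner of $X$ is symplectic. The hyper-K\"ahler SYZ theorem \cite{OAI26} is used only for hyper-K\"ahler factors with $b_2=4$, of which no example is known. The case of hyper-K\"ahler manifolds with $b_2\neq4$ depends on neither.
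\end{remark}

\begin{remark}
Our argument does not show that partners are deformation equivalent, and it gives no explicit bound for their number. It says nothing about strict Calabi--Yau manifolds of dimension at least three.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:llv} describes the second cohomology and the LLV algebra of a symplectic variety. Theorem \ref{thm:data} is proved in Section \ref{sec:cusps}. Section \ref{sec:hk} contains the results needed on the hyper-K\"ahler factors, and Section \ref{sec:torelli} proves Theorem \ref{thm:torelli}. In Section \ref{sec:end} we deduce Theorem \ref{thm:main} and its corollary. The input from reduction theory is recorded in the Appendix.

\section{The Looijenga--Lunts--Verbitsky algebra for symplectic varieties}\label{sec:llv}

\subsection{The minimal split covering}
Let $Y$ be a projective manifold with $c_1(Y)=0$ in real cohomology. By \cite{Bea83a} and \cite[\S3]{Bea83b}, there is a finite \'etale Galois covering
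\[
p:\widehat Y=A\times S\longrightarrow Y
\]
with group $G$, where $A$ is an abelian variety and $S$ is simply connected with trivial canonical bundle. Every automorphism of $\widehat Y$ is the product of an automorphism of $A$ and an automorphism of $S$, and the latter permutes the irreducible factors of $S$. The covering is \emph{minimal} if no element $g\ne1$ of $G$ acts by a translation on $A$ and trivially on $S$. A minimal covering exists and is unique up to isomorphism. We always use the minimal one.

\begin{lemma}\label{lem:degree}
In a smooth projective family of manifolds with $c_1=0$, the order $|G|$ is locally constant.
\end{lemma}

\begin{proof}
The minimal covering of one fiber extends to $G$-coverings $\widehat Y_b\to Y_b$ of the nearby fibers. Since $H^1(S,\mathcal O_S)=H^0(S,T_S)=0$, we have $H^1(T_{A\times S})=H^1(T_A)\oplus H^1(T_S)$. Both factors have unobstructed deformations. Hence the product of their Kuranishi families is the Kuranishi family of $A\times S$, and $\widehat Y_b=A_b\times S_b$.

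Let $g\ne1$. On the given fiber, $g$ acts nontrivially on $H^1(A,\ZZ)$ or nontrivially on $S$. Either property persists for nearby $b$. Thus the covering of $Y_b$ is minimal.
\end{proof}

\subsection{The second cohomology}\label{subsec:H2}
Assume now that $Y$ is symplectic. The pull-back of a symplectic form is a sum of symplectic forms on the factors of $\widehat Y$. Therefore $S=X_1\times\dots\times X_r$ with all $X_i$ hyper-K\"ahler, and $\dim A$ is even.

Number the factors so that $X_1,\dots,X_s$ represent the $G$-orbits. For $1\le i\le s$, let $r_i$ be the size of the orbit of $X_i$, and let $G_i\subset\Aut(X_i)$ be the image of its stabilizer. The group $G_i$ preserves the symplectic form of $X_i$. Put
\[
L_0=H^2(A,\ZZ)^G,\qquad L_i=H^2(X_i,\ZZ)^{G_i}\quad(1\le i\le s),
\]
and let $P_j$ be the restriction to $L_j$ of the top intersection form of the corresponding factor. (If $A$ is a point, then $L_0=0$ and $P_0=1$.) We regard $H_Y$ as a sublattice of $H^2(\widehat Y,\ZZ)$ by means of $p^*$. The K\"unneth formula and the transfer give
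\begin{equation}\label{eq:lattice}
|G|\cdot\widehat H\subset H_Y\subset \widehat H,\qquad\text{where}\quad \widehat H:=H^2(\widehat Y,\ZZ)^G=L_0\oplus L_1\oplus\dots\oplus L_s .
\end{equation}
The last equality is a decomposition of Hodge structures. Writing $x_j$ for the components of $x$, we have
\begin{equation}\label{eq:product}
|G|\cdot P_Y(x)=m\cdot P_0(x_0)\prod_{i=1}^sP_i(x_i)^{r_i},
\end{equation}
where $m$ is the multinomial coefficient formed from the dimensions of the factors of $\widehat Y$.

For a polynomial $R$ on a vector space, let $\rad R$ be the space of vectors $v$ with $\partial_vR=0$. Let $\cC_Y\subset H^{1,1}(Y,\RR)$ be the set of classes $x$ such that $x_0$ is K\"ahler on $A$ and, for $i\ge1$, $x_i$ lies in the positive cone of $X_i$.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item The polynomial $P_j$ on $L_j\otimes\QQ$ has zero radical.
\item The cone $\cC_Y$ contains the ample classes, and it is a connected component of $\{P_Y\neq0\}\subset H^{1,1}(Y,\RR)$.
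\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k\ge2$ be the dimension of the factor, and let $\eta$ be an invariant ample class on it. If $v\in\rad P_j$, then $\int v\,y\,\eta^{k-2}=0$ for all invariant $y$. By averaging, the same holds for all $y\in H^2$. Hard Lefschetz and Poincar\'e duality give $v=0$.

(2) The set $\cC_Y$ is open and convex, and it contains the K\"ahler cone. By \eqref{eq:product}, $P_Y$ is positive on $\cC_Y$ and vanishes on its boundary.
\end{proof}

\subsection{The LLV algebra}
Let $h$ be the operator which acts on $H^k(Y,\QQ)$ by $k-d$. For $x\in H^2(Y,\QQ)$, let $e_x$ be the cup product with $x$. If $x$ has the hard Lefschetz property, there is a unique $\Lambda_x$ such that $(e_x,h,\Lambda_x)$ is an $\mathfrak{sl}_2$-triple, and $\Lambda_x$ is a rational function of $x$. The LLV algebra $\fg(Y)\subset\End H^*(Y,\QQ)$ is generated by these triples. It is semisimple \cite[(1.9)]{LL97}, and it is graded by $\operatorname{ad}h$.

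We need one fact about its structure. A complete description of $\fg(Y)$ is given in \cite{Lei26}.

\begin{lemma}\label{lem:g2}
If $Y$ is symplectic, then $\fg(Y)_2=\{e_x: x\in H^2(Y,\QQ)\}$.
\end{lemma}

\begin{proof}
For complex tori and hyper-K\"ahler manifolds, this is part of the computation of the LLV algebra in \cite[\S\S3--4]{LL97}. Let $\widehat\fg=\fg(A)\oplus\bigoplus_{i=1}^r\fg(X_i)$ act on $H^*(\widehat Y,\QQ)$ through the K\"unneth decomposition. Its part of degree $2$ consists of the operators $e_y$ with $y\in H^2(\widehat Y,\QQ)$.

The centralizer of $G$ in $\widehat\fg$ acts on $H^*(\widehat Y,\QQ)^G=H^*(Y,\QQ)$. Let $\fg'$ be its image, a graded Lie algebra. If $e_y$ commutes with $G$, then $y=e_y(1)$ is invariant. Hence $\fg'_2=\{e_x:x\in H^2(Y,\QQ)\}$.

For $x$ in a dense Zariski open subset of $H^2(Y,\QQ)$, each K\"unneth component of $p^*x$ has the hard Lefschetz property on its factor. For such $x$, the operator $\Lambda_{p^*x}$ is the sum of the corresponding operators on the factors, so it lies in $\widehat\fg$. By uniqueness, it commutes with $G$ and restricts to $\Lambda_x$. Thus $\Lambda_x\in\fg'$ for these $x$, and by density whenever $\Lambda_x$ is defined. Therefore $\fg(Y)\subset\fg'$, which proves the lemma.
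\end{proof}

\subsection{The Mumford--Tate group}\label{subsec:mt}
Let $X$ be a symplectic variety. The \emph{Hodge operator} $f\in\End H^*(X,\RR)$ acts on $H^{p,q}$ by $\sqrt{-1}\,(q-p)$. It belongs to $\fg(X)_\RR$ \cite[\S2.4]{Tae23}.

Let $\mathbf G\subset\GL(H^*(X,\QQ))$ be the connected semisimple $\QQ$-group with Lie algebra $\fg(X)$. Let $\mathbf M$ be the special Mumford--Tate group, that is, the smallest $\QQ$-subgroup of $\GL(H^*(X,\QQ))$ whose real Lie algebra contains $f$. Then $\mathbf M\subset\mathbf G$; for hyper-K\"ahler manifolds, this inclusion is in \cite[\S2.3]{GKLR22}. The group $\mathbf M$ is reductive, because $X$ is projective. Hence the connected centralizer
\begin{equation}\label{eq:Z}
\mathbf Z=Z_{\mathbf G}(\mathbf M)^\circ
\end{equation}
is a connected reductive $\QQ$-group. A rational endomorphism commutes with $\mathbf M$ if and only if it commutes with $f$. So the Lie algebra of $\mathbf Z$ over $\QQ$ is $\{\xi\in\fg(X):[\xi,f]=0\}$.

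\section{Fourier--Mukai partners and cusps}\label{sec:cusps}
In this section we prove Theorem \ref{thm:data}.

\subsection{Derived invariants}
For a smooth projective variety $Y$, let $\cK_Y\subset H^*(Y,\QQ)$ be the image of $K^0_{\rm top}(Y)\oplus K^1_{\rm top}(Y)$ under the Mukai vector $v(\xi)=\ch(\xi)\sqrt{\td_Y}$. It is a lattice of full rank, and it is the direct sum of its even and odd parts. We use the following known results.

\begin{theorem}\label{thm:known}
Let $X$ be a symplectic variety, let $Y$ be a smooth projective variety, and let $\Phi:D^b(Y)\to D^b(X)$ be an equivalence. Let $\Phi^H:H^*(Y,\QQ)\to H^*(X,\QQ)$ be the induced isomorphism.
\begin{enumerate}
\item $Y$ is symplectic, and $\dim Y=\dim X$.
\item $\Phi^H$ commutes with the Hodge operators.
\item $\Phi^H(\cK_Y)=\cK_X$.
\item $\Phi^H\,\fg(Y)\,(\Phi^H)^{-1}=\fg(X)$.
\end{enumerate}
\end{theorem}

That $Y$ is symplectic is \cite[Theorem 0.4]{HNW11} for hyper-K\"ahler $X$, and \cite[Propositions 3.2 and 3.3]{Ab26} in general. The equality of dimensions and part (2) are \cite[Propositions 4.1 and 5.39]{Huy06}. For (3), see \cite[\S2]{AT14} or \cite[\S6.1]{Tae23}. Part (4) is \cite[Theorem A]{Tae23}.

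\subsection{The degree filtration}
Put $F^k_Y=\bigoplus_{j\ge k}H^j(Y,\QQ)$, and let $\gr^k\cK_Y\subset H^k(Y,\QQ)$ be the projection of $\cK_Y\cap F_Y^k$. In general $\gr^k\cK_Y$ can differ from the integral cohomology. It does not in the three degrees that we need.

\begin{lemma}\label{lem:gr}
We have $\gr^0\cK_Y=\ZZ\cdot1$, $\gr^2\cK_Y=H_Y$, and $\gr^{2d}\cK_Y=\ZZ\cdot\pt$.
\end{lemma}

\begin{proof}
Only classes $\xi\in K^0_{\rm top}(Y)$ contribute. The component of $v(\xi)$ of degree $0$ is the rank of $\xi$. If the rank is zero, the component of degree $2$ is $c_1(\xi)$. Every element of $H^2(Y,\ZZ)$ arises in this way, with $\xi=[N]-1$ for a topological line bundle $N$.

Finally, if $v(\xi)=c\cdot\pt$, then $\ch(\xi)=c\cdot\pt$. So $c=\int_Y\ch(\xi)\td_Y$, which is an integer by the Atiyah--Hirzebruch integrality theorem. The structure sheaf of a point gives $c=1$.
\end{proof}

\begin{proposition}\label{prop:filtration}
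Let $Y$ and $Y'$ be symplectic varieties of dimension $d$. Let $\psi:H^*(Y,\QQ)\to H^*(Y',\QQ)$ be a linear isomorphism which commutes with the Hodge operators and satisfies
\[
\psi(\cK_Y)=\cK_{Y'},\qquad \psi\,\fg(Y)\,\psi^{-1}=\fg(Y'),\qquad \psi(F^k_Y)=F^k_{Y'}\ \text{ for all }k.
\]
Then $Y$ and $Y'$ have isomorphic Fujiki data.
\end{proposition}

\begin{proof}
Write $\psi=\psi_0+\psi_1+\cdots$, where $\psi_k$ raises the degree by $k$. The map $\psi_0$ is the graded isomorphism induced by $\psi$. It commutes with the Hodge operators, since these have degree $0$, and it carries $\gr^k\cK_Y$ onto $\gr^k\cK_{Y'}$.

By Lemma \ref{lem:gr}, $\psi_0(1)=\pm1$. Replacing $\psi$ by $-\psi$ if necessary, we assume $\psi_0(1)=1$. By the same lemma, $\psi_0(\pt)=\epsilon\cdot\pt$ with $\epsilon=\pm1$, and $\psi_0$ restricts to an isomorphism of integral Hodge structures
\[
\phi:H_Y\longrightarrow H_{Y'}.
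\]

Let $x\in H^2(Y,\QQ)$. The operator $\psi e_x\psi^{-1}$ lies in $\fg(Y')$, and its component of degree $2$ is $\psi_0e_x\psi_0^{-1}$. Since $\fg(Y')$ is graded, this component also lies in $\fg(Y')$. By Lemma \ref{lem:g2}, it equals $e_{x'}$ for some $x'\in H^2(Y',\QQ)$. Evaluating at $1$ gives $x'=\phi(x)$. Consequently
\[
\phi(x)^d=(e_{\phi(x)})^d(1)=\psi_0\bigl((e_x)^d(1)\bigr)=\psi_0(x^d),
\]
that is, $P_{Y'}(\phi(x))=\epsilon P_Y(x)$.

It remains to find the sign. Let $\sigma$ be a symplectic form on $Y$, and let $\tau=\phi(\sigma)\in H^{2,0}(Y')$. Then
\[
P_Y(\sigma+\bar\sigma)=\binom{2n}{n}\int_Y\sigma^n\bar\sigma^n>0,\qquad P_{Y'}(\tau+\bar\tau)=\binom{2n}{n}\int_{Y'}\tau^n\bar\tau^n\ge0 .
\]
Hence $\epsilon=1$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:data}}
Let $\mathbf Z$ be the group \eqref{eq:Z} attached to $X$, and consider the arithmetic group
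\[
\Gamma=\mathbf Z(\QQ)\cap\GL(\cK_X).
\]
For each partner $Y$, choose an equivalence $\Phi_Y:D^b(Y)\to D^b(X)$. Transport the degree operator of $Y$ by $\Phi_Y^H$ to an operator $h_Y$ on $H^*(X,\QQ)$. By Theorem \ref{thm:known}, $h_Y$ lies in $\fg(X)$ and commutes with $f$. So it lies in the Lie algebra of $\mathbf Z$.

The operator $h_Y$ is diagonalizable over $\QQ$, with integer eigenvalues in $[-d,d]$. It is therefore the derivative of a cocharacter $\mathbb G_m\to\mathbf Z$ defined over $\QQ$, with weights in $[-d,d]$. Up to a shift of the indices by $d$, the filtration defined by this cocharacter is $\Phi_Y^H(F^\bullet_Y)$. By Lemma \ref{lem:cusps}, these filtrations lie in finitely many $\Gamma$-orbits. We call the orbit of $\Phi_Y^H(F^\bullet_Y)$ the \emph{cusp} of $(Y,\Phi_Y)$.

Suppose that $Y$ and $Y'$ have the same cusp, and let $\gamma\in\Gamma$ carry the first filtration to the second. The element $\gamma$ preserves $\cK_X$, commutes with $f$, and normalizes $\fg(X)$. Thus
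\[
\psi=(\Phi_{Y'}^H)^{-1}\circ\gamma\circ\Phi_Y^H
\]
satisfies the assumptions of Proposition \ref{prop:filtration}, and the Fujiki data of $Y$ and $Y'$ are isomorphic. \qed

\begin{example}
For a K3 surface $X$, the filtration of a partner is $\QQ w\subset w^\perp$, where $w$ is a primitive isotropic algebraic vector in the Mukai lattice. Proposition \ref{prop:filtration} then reduces to Mukai's description of $H_Y$ as $w^\perp/\ZZ w$. The relation between partners and cusps in this case was studied by Ma \cite{Ma09}. In higher dimension the argument needs no integral structure on the Mukai completion of $H^2$, and it does not require the elements of $\Gamma$ to come from autoequivalences.
\end{example}

\section{The hyper-K\"ahler factors}\label{sec:hk}

We will use the theorem of Koll\'ar and Matsusaka \cite{KM83} in the following form. The polarized manifolds $(Y,\eta)$ of dimension $d$ with $c_1(Y)=0$ and bounded $\int_Y\eta^d$ are fibers of finitely many smooth projective polarized families, over smooth connected quasi-projective bases.

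\subsection{Making a positive class ample}
The first statement is an equivariant version of an argument of Huybrechts \cite[\S2]{Huy03a}.

\begin{lemma}\label{lem:twistor}
Let $G$ be a finite group of symplectic automorphisms of a hyper-K\"ahler manifold $X$. Let $\lambda\in H^2(X,\ZZ)^G$ be a $(1,1)$-class in the positive cone. Then the underlying manifold carries a $G$-invariant hyper-K\"ahler complex structure, deformation equivalent to the given one, for which $\lambda$ is ample.
\end{lemma}

\begin{proof}
Put $W=H^2(X,\QQ)^G$. The group $G$ acts on the Kuranishi family of $X$. By the local Torelli theorem, the fixed locus in the base is identified with an open subset of the quadric $\{q_X=0\}\subset\PP(W_\CC)$. This quadric is smooth of positive dimension, since $q_X|_W$ is nondegenerate and $W_\RR$ contains a positive $3$-space. Over the fixed locus, the family is $G$-equivariantly trivial as a family of differentiable manifolds.

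Let $X_t$ be a very general fiber over this locus, close to $X$. No nonzero element of $W$ has type $(1,1)$ on $X_t$. The average over $G$ of any rational $(1,1)$-class is therefore zero, so every such class is orthogonal to $W$.

The class of a curve in $X_t$ would correspond, under $q_X$, to a rational $(1,1)$-class which pairs positively with a $G$-invariant K\"ahler class. Hence $X_t$ contains no curves, and its K\"ahler cone equals its positive cone \cite{Huy03b,Bou01}. The $(1,1)$-component $\omega$ of $\lambda$ on $X_t$ is close to $\lambda$. It is therefore a $G$-invariant K\"ahler class.

By uniqueness, the Ricci-flat metric in the class $\omega$ is $G$-invariant. The symplectic form $\sigma_t$ is also $G$-invariant, so $G$ preserves every complex structure in the twistor family of this metric. The class $\lambda$ lies in the span of $\omega$, $\operatorname{Re}\sigma_t$ and $\operatorname{Im}\sigma_t$. It is thus a K\"ahler class for one of these complex structures. Being integral, it is ample.
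\end{proof}

\subsection{Manifolds with a given transcendental lattice}
For a projective hyper-K\"ahler manifold $X$, let $T(X)\subset H^2(X,\ZZ)$ be the transcendental lattice, with its Hodge structure and the form $q_X$. The next statement is known for $b_2\ge5$; compare \cite{Huy18}. We recall the proof in order to include small $b_2$.

\begin{proposition}\label{prop:hk}
A deformation class of hyper-K\"ahler manifolds contains only finitely many isomorphism classes of projective $X$ with $T(X)$ Hodge isometric to a given lattice $T$.
\end{proposition}

\begin{proof}
Fix $X_0$ in the class, put $L=H^2(X_0,\ZZ)$, and identify each $H^2(X,\ZZ)$ with $L$ by parallel transport. The isometric embeddings of the nondegenerate lattice $T$ in $L$ form finitely many $\mathrm O(L)$-orbits \cite[Theorem 6.9]{BHC62}. The monodromy group $\Mon^2(X_0)$ has finite index in $\mathrm O(L)$ \cite{Ver13}. So the periods of the manifolds $X$ lie in finitely many $\Mon^2(X_0)$-orbits. By the global Torelli theorem (\cite{Ver13}, \cite[Theorem 1.3]{Mar11}), the manifolds $X$ lie in finitely many birational classes.

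It remains to see that a projective $X$ has finitely many birational hyper-K\"ahler models. For $b_2\ge5$, this follows from the boundedness of the squares of wall classes \cite{AV17,AV20}, together with \cite{MY15}. It is clear if the Picard number is one. The only other possibility is that $b_2=4$ and the Picard number is two.

In that case, the ample cones of the models are chambers in the two-dimensional movable cone, and a chamber determines its model. By \cite[Theorem 6.25]{Mar11}, there is a rational polyhedral cone $\Pi$ in the closed movable cone which meets a $\Bir(X)$-translate of every chamber. It suffices to show that $\Pi$ meets finitely many chambers.

Suppose it does not. The chambers are locally finite in the big cone \cite[Corollary 1.1.5]{BCHM10}, so they accumulate at an isotropic extremal ray of $\Pi$. Let $\ell$ be an integral generator of this ray. On a very general small deformation of $(X,\ell)$, all rational $(1,1)$-classes are proportional to $\ell$, so $\ell$ is nef \cite{Huy03b}. By \cite{OAI26}, a nonzero nef isotropic line bundle on a hyper-K\"ahler manifold is semiample. By countability and semicontinuity, some positive multiple of $\ell$ is the class of an effective divisor $D$ on $X$.

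Crossing the successive walls in the direction of $\ell$ now gives an infinite sequence of $(K+\varepsilon D)$-flips, for small $\varepsilon>0$. But every log minimal model program for a log canonical pair on a projective hyper-K\"ahler manifold terminates \cite{LP16}. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:pairs}
For a given deformation class and a given $T$, there are finitely many isomorphism classes of pairs $(X,G)$, where $X$ is as in Proposition \ref{prop:hk} and $G\subset\Aut(X)$ is finite.
\end{corollary}

\begin{proof}
By Cattaneo and Fu \cite{CF19}, the automorphism group of a projective hyper-K\"ahler manifold has finitely many conjugacy classes of finite subgroups.
\end{proof}

\section{Symplectic varieties with a given Fujiki datum}\label{sec:torelli}
In this section we prove Theorem \ref{thm:torelli}. We first treat the case in which an ample class is part of the data, and then reduce to it.

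\subsection{The polarized case}

\begin{proposition}\label{prop:polarized}
There are only finitely many isomorphism classes of symplectic varieties $Y$ which admit an ample class $\eta_Y$ such that $(H_Y,P_Y,\eta_Y)$ is isomorphic to a given triple $(H,P,\eta)$.
\end{proposition}

\begin{proof}
The volume of $\eta_Y$ is $P(\eta)$. By Koll\'ar--Matsusaka, it is enough to treat the fibers of one smooth projective polarized family $\mathcal Y\to B$, with $B$ smooth, connected and quasi-projective, and with $c_1(Y_b)=0$. Let $\mathcal H$ be the variation of Hodge structure with fibers $H_{Y_b}$. Up to the choice of an overall sign, it is polarized by the flat form
\[
Q(x,y)=2\int x\,\eta_b^{d-1}\int y\,\eta_b^{d-1}-\int\eta_b^{d}\int xy\,\eta_b^{d-2}.
\]
This form depends only on the top intersection form and the ample class. The same formula therefore polarizes $H$, and every isomorphism of triples is an isometry.

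Such an isomorphism $u:H\to H_{Y_b}$ is an integral Hodge class in the polarized variation $\Hom(H,\mathcal H)$ of weight zero. Its self-pairing is $\operatorname{tr}(u^\dagger u)=\operatorname{rk}H$. By Cattani--Deligne--Kaplan \cite[Theorem 1.1]{CDK95}, the pairs $(b,u)$, with $u$ an integral Hodge class of bounded self-pairing, form an algebraic variety finite over $B$. This variety has finitely many connected components.

Let $B'$ be a component which contains a point $(b,u)$ with $Y_b$ symplectic and $u$ an isomorphism of triples. Over $B'$, the section $u$ is flat. So it is an isomorphism of Fujiki data at every point.

Fix $\sigma\in H^{2,0}$ with $P(\sigma+\bar\sigma)\ne0$. At every point of $B'$, the holomorphic form $\tau=u(\sigma)$ satisfies $\tau^n\ne0$. Since $c_1(Y_b)=0$, the section $\tau^n$ of the canonical bundle has no zeros, and $\tau$ is symplectic.

Stratify $B'$ into finitely many smooth connected varieties. Along a stratum, the class of $\tau$ is flat and has type $(2,0)$. Hence contraction with $\tau$ kills the image of the Kodaira--Spencer map. This contraction is an isomorphism $H^1(T_{Y_b})\to H^1(\Omega^1_{Y_b})$, so the Kodaira--Spencer map vanishes identically. As $h^1(T_{Y_b})=h^{1,1}(Y_b)$ is constant, the family is locally trivial along the stratum \cite[Theorem 4.6]{Kod86}. Each stratum thus contributes one isomorphism class.
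\end{proof}

\subsection{Bounding the split covering}\label{subsec:bound}
Fix a Fujiki datum $(H,P)$. For each symplectic variety $Y$ with this datum, choose an identification $(H_Y,P_Y)=(H,P)$. The semi-algebraic set $\{P\ne0\}\subset H^{1,1}_\RR$ has finitely many connected components. By Lemma \ref{lem:cone}(2), we may restrict attention to those $Y$ for which $\cC_Y$ is one fixed component $\cC$.

Fix a class $\lambda\in H$ which is ample on one of these varieties. Then $\lambda\in\cC_Y$ for all of them, although $\lambda$ need not be nef on $Y$. We use the notation of \S\ref{subsec:H2} for a variable $Y$ in this set. All bounds below depend only on $(H,P,\lambda)$.

\begin{lemma}\label{lem:boundG}
The order $|G|$ and the positive integers $P_j(\lambda_j)$ are bounded. The factors $X_i$ belong to finitely many deformation classes.
\end{lemma}

\begin{proof}
For $1\le i\le s$, apply Lemma \ref{lem:twistor} to $(X_i,G_i,\lambda_i)$. We obtain a $G_i$-invariant complex structure $X_i'$ for which $\lambda_i$ is ample. Transport it by $G$ to the other factors in the orbit of $X_i$. This is well defined by $G_i$-invariance. Keep the complex structure of $A$, for which $\lambda_0$ is already ample.

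The action of $G$ on $A\times X_1'\times\dots\times X_r'$ is holomorphic. As an action by diffeomorphisms it is unchanged. So it is free, and it defines the minimal split covering of the quotient $Y'$. The manifold $Y'$ has $c_1=0$, and $\lambda$ is an ample class on it of volume $P(\lambda)$. By Koll\'ar--Matsusaka and Lemma \ref{lem:degree}, $|G|$ is bounded.

By \eqref{eq:lattice}, the components $\lambda_j$ are integral. So the numbers $P_j(\lambda_j)$ are positive integers, and \eqref{eq:product} gives $P_j(\lambda_j)\le|G|\,P(\lambda)$. The last assertion follows from Koll\'ar--Matsusaka applied to $(X_i',\lambda_i)$.
\end{proof}

\begin{lemma}\label{lem:summands}
The triples $(L_j,P_j,\lambda_j)$, for $0\le j\le s$, with their Hodge structures, fall into finitely many isomorphism classes. So do the pairs $(X_i,G_i)$.
\end{lemma}

\begin{proof}
By \eqref{eq:lattice}, we have $H\subset\widehat H\subset|G|^{-1}H$. This leaves finitely many possibilities for the lattice $\widehat H\subset H_\QQ$.

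View $P_j$ as a polynomial on $H_\QQ$ through the projection to $L_j\otimes\QQ$. By \eqref{eq:product} it divides $P$, so there are finitely many possibilities for it up to a scalar. The scalar is determined by the bounded positive integer $P_j(\lambda_j)$. By Lemma \ref{lem:cone}(1), the radical of $P_j$ in $H_\QQ$ is the sum of the other summands. Hence
\[
L_j\cong\widehat H/(\widehat H\cap\rad P_j)
\]
as Hodge structures, and $\lambda_j$ is the image of $\lambda$. This proves the first assertion.

Let $i\ge1$. The form $q_{X_i}|_{L_i}$ is determined by $P_i$, the Fujiki constant of $X_i$, and the condition $q_{X_i}(\lambda_i)>0$. By Lemma \ref{lem:boundG}, the Fujiki constant takes finitely many values. Since $G_i$ acts symplectically, $T(X_i)$ is contained in the primitive sublattice $L_i$. It is the smallest primitive sublattice of $L_i$ whose complexification contains the $(2,0)$-part. So $T(X_i)$ lies in finitely many Hodge isometry classes, and Corollary \ref{cor:pairs} gives the second assertion.
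\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:torelli}}
For each of the finitely many pairs $(X_i,G_i)$ in Lemma \ref{lem:summands}, choose once and for all a $G_i$-invariant integral ample class $\eta_i$. Put $\eta_0=\lambda_0$. Then the triples $(L_j,P_j,\eta_j)$, for $0\le j\le s$, fall into finitely many isomorphism classes.

The class $\widehat\eta=(\eta_0,\dots,\eta_s)\in\widehat H$ is ample on $\widehat Y$. By \eqref{eq:lattice}, the class $\eta_Y=|G|\,\widehat\eta$ lies in $H_Y$, and it is ample on $Y$.

By \eqref{eq:lattice} and \eqref{eq:product}, the triple $(\widehat H,P_Y,\eta_Y)$ is determined by the triples $(L_j,P_j,\eta_j)$ and the bounded integers $s$, $r_i$ and $|G|$. Inside $\widehat H$, the lattice $H_Y$ is one of the finitely many subgroups containing $|G|\,\widehat H$. Therefore the triples $(H_Y,P_Y,\eta_Y)$ fall into finitely many isomorphism classes. Proposition \ref{prop:polarized} completes the proof. \qed

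\section{Kawamata's conjecture for symplectic varieties}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The partners of a symplectic variety are symplectic, by Theorem \ref{thm:known}(1). They have finitely many Fujiki data, by Theorem \ref{thm:data}. Each datum belongs to finitely many varieties, by Theorem \ref{thm:torelli}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) Let $Y$ be a partner of $X$. The canonical bundles of $X$ and $Y$ have the same order, and the canonical covers $\widetilde X$ and $\widetilde Y$ are derived equivalent (\cite{BM17}, see also \cite[\S7.3]{Huy06}). By \cite{HNW11} and Theorem \ref{thm:main}, $\widetilde Y$ is one of finitely many projective hyper-K\"ahler manifolds. Each of these has finitely many quotients by finite groups, up to isomorphism \cite{CF19}.

(2) A symplectic form on $X\times E$ has the shape $\sigma+\theta\wedge dz$, with $\sigma$ and $\theta$ holomorphic forms on $X$. The assumption therefore holds for every elliptic curve. Choose $E$ with $\Hom(\Alb X,E)=0$.

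If $Y$ is a partner of $X$, then $Y\times E$ is a partner of $X\times E$. So the varieties $Y\times E$ fall into finitely many isomorphism classes. By Popa and Schnell \cite{PS11}, $\Alb Y$ is isogenous to $\Alb X$, and thus every morphism $Y\to E$ is constant. An isomorphism $Y\times E\to Y'\times E$ must then map $Y\times\{0\}$ onto a fiber $Y'\times\{e\}$. Hence $Y\times E$ determines $Y$.
\end{proof}

\appendix
\section{Filtrations and arithmetic groups}

Let $\cK$ be a free $\ZZ$-module of finite rank. Let $\mathbf Z\subset\GL(\cK_\QQ)$ be a connected reductive $\QQ$-subgroup, and put $\Gamma=\mathbf Z(\QQ)\cap\GL(\cK)$. For a cocharacter $\mu:\mathbb G_m\to\mathbf Z$ defined over $\QQ$, let $F^k_\mu\subset\cK_\QQ$ be the sum of the weight spaces of weight at least $k$. The following is a standard consequence of reduction theory.

\begin{lemma}\label{lem:cusps}
Fix $d\ge0$. The filtrations $F_\mu^\bullet$, for $\mu$ with all weights in $[-d,d]$, form finitely many $\Gamma$-orbits.
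\end{lemma}

\begin{proof}
Fix a maximal $\QQ$-split torus $\mathbf S\subset\mathbf Z$. All such tori are conjugate under $\mathbf Z(\QQ)$ \cite[Theorem 20.9]{Bor91}. So every $\mu$ is $\mathbf Z(\QQ)$-conjugate to a cocharacter of $\mathbf S$. The torus $\mathbf S$ acts faithfully on $\cK_\QQ$, so a cocharacter of $\mathbf S$ is determined by its pairings with the finitely many weights of this representation. Hence only finitely many cocharacters $\mu_1,\dots,\mu_t$ of $\mathbf S$ have all weights in $[-d,d]$.

The filtration $F^\bullet_{\mu_a}$ is preserved by the parabolic $\QQ$-subgroup
\[
\mathbf P_a=\{z\in\mathbf Z:\ \textstyle\lim_{u\to0}\mu_a(u)\,z\,\mu_a(u)^{-1}\ \text{exists}\}.
\]
The set of $\Gamma$-orbits in $\mathbf Z(\QQ)\cdot F^\bullet_{\mu_a}$ is therefore a quotient of $\Gamma\backslash\mathbf Z(\QQ)/\mathbf P_a(\QQ)$. This double coset space is finite \cite[Proposition 15.6]{Bor69}.
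\end{proof}

\end{document}
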